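# Nonuniqueness for the one-dimensional hard-sphere Boltzmann equation with finite entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Boltzmann equation for hard spheres with one space variable and three velocity variables. We construct a compactly supported initial datum, smooth away from one point and of arbitrarily small mass, energy and entropy, from which a continuum of DiPerna–Lions solutions emanates. On a time interval on which they already differ, all these solutions have integrable gain and loss terms and conserve mass, momentum and energy locally. The datum consists of infinitely many cold sliding layers, in which a chain reaction may or may not start at the initial time. The main tool is a recollision estimate that holds on small sublevels of the entropy, uniformly in the number of layers.

## 1 Introduction

We consider a gas of hard spheres in plane symmetry. Its distribution function $f(t,x,v)\ge0$ depends on the position $x\in\mathbb R$ and the velocity $v=(\xi,v_2,v_3)\in\mathbb R^3$, and it solves
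$$
\partial_tf+\xi\,\partial_xf=Q^+(f)-Q^-(f)=\int_{\mathbb R^3}\int_{\mathbb S^2}u\,\big(f'f'_*-ff_*\big)\,d\sigma\,dv_* . \tag{1.1}
$$
Here $d\sigma$ is the uniform probability measure on $\mathbb S^2$, and $f_*,f',f'_*$ are the values of $f$ at $v_*,v',v'_*$, where
$$
u=|v-v_*|,\qquad v'=\frac{v+v_*}2+\frac u2\,\sigma,\qquad v'_*=\frac{v+v_*}2-\frac u2\,\sigma .
$$
The physical a priori bounds single out the state space
$$
\mathbf X:=\Big\{\,\phi\ge0\ \Big|\ \iint\phi\,\big(1+x^2+|v|^2+|\log\phi|\big)\,dx\,dv<\infty\Big\}.
$$

For every datum in $\mathbf X$, the theory of DiPerna and Lions [DiL89, DiL91] provides a global *renormalized solution*. This means that $Q^\pm(f)/(1+f)$ is locally integrable and that
$$
(\partial_t+\xi\partial_x)\log(1+f)=\frac{Q^+(f)-Q^-(f)}{1+f}
$$
in the sense of distributions. The solution also satisfies the entropy inequality
$$
\iint f(t)\log f(t)+\frac14\int_0^t\!\int\!\iiint u\,(f'f'_*-ff_*)\log\frac{f'f'_*}{ff_*}\ \le\ \iint f(0)\log f(0). \tag{1.2}
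$$
Uniqueness is not part of this theory, see the discussion in [Vil02]. It holds in the presence of a sufficiently regular solution [Lio94]. In the spatially homogeneous case it holds among energy-conserving solutions [MiW99], and the counterexample in [Wen99] relies on an increase of the energy.

Plane symmetry is the most favorable inhomogeneous setting. Using a functional of Bony [Bon87], Cercignani [Cer95, Cer05] showed for suitable kernels that renormalization can be dispensed with. Biryuk, Craig and Panferov [BCP06] obtained unique strong solutions for bounded data and a class of bounded kernels, under a smallness condition. The purpose of this paper is to show that, for hard spheres, **uniqueness in $\mathbf X$ fails even in plane symmetry and for small data**. It is not restored by requiring integrable collision terms, the local conservation laws and (1.2).

The mechanism is as follows. Consider a cold layer of mass $m$ that slides in the direction $e_2$ with speed $U$. A much slower particle with normal velocity $\xi$ crosses it without a collision with probability about $\exp(-mU/|\xi|)$. Hence even a very light layer is opaque to sufficiently slow particles. Each collision releases *two* particles with normal velocities of order $U$, and to these the layer is almost transparent.

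We arrange infinitely many layers around $x=0$ such that each one is opaque to the particles released by its inner neighbor. The moving mass can then almost double from one layer to the next, whereas the masses of the layers grow only by the factor $3/2$. A seed of arbitrarily small mass, placed far enough inside, therefore has an effect of fixed size.

Infinite chains are a known source of nonuniqueness, see [Lan75] for infinite particle systems and [Nor99] for the coagulation equation. In the present case the difficulty is to exclude that secondary collisions stop the reaction, or start it when there is no seed. Both possibilities are ruled out by counting collisions with the weight $u^{-1/2}$.

The paper is organized as follows. In Section 2 we work with a regularized equation and data of size $\varepsilon$. We show that the integral $\Lambda(\xi)$ of the density along the ray of slope $\xi$ from a given point satisfies
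$$
\frac1{|I|}\int_I\Lambda(\xi)^{1/2}\,d\xi\le C\Big(\frac{\varepsilon}{|I|}\Big)^{1/2}\qquad\text{for all intervals }I,
$$
and we deduce the recollision estimate in Proposition 2.4. Section 3 introduces data with finitely many layers and gives upper bounds for the number of collisions. In Section 4 we prove that a seed sets off all layers. In Section 5 the number of layers tends to infinity and the seed disappears, which leads to the main result, Theorem 5.2.

We recall, but have not been able to verify, a 2026 preprint of OpenAI on nonuniqueness for the periodic hard-sphere equation in three space dimensions. It is not used here, and we claim no priority for nonuniqueness without a symmetry constraint. We know of no earlier example depending on a single space variable.

## 2 Counting collisions

### 2.1 The regularized equation

We write $\rho=\int f\,dv$. Following [DiL89], for $n\in\mathbb N$ we replace the rate $u$ in (1.1) by
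$$
b=\frac{\min\{u,n\}}{1+\rho(t,x)/n}\ \le\ u .
$$
The regularized equation reads
$$
\partial_tf+\xi\partial_xf+\nu f=\Gamma,\qquad f(0)=\phi, \tag{2.1}
$$
where
$$
\nu=\int b\,f_*\,dv_*\qquad\text{and}\qquad\int\Gamma\,\psi\,dv=\iiint b\,ff_*\,\psi(v')\,d\sigma\,dv_*\,dv\quad\text{for all }\psi\ge0 .
$$

The collision operator in (2.1) is globally Lipschitz continuous on the nonnegative cone of $L^1$, and $\nu\le n^2$. Thus a bounded, compactly supported $\phi\ge0$ gives a unique global solution $f\ge0$, which depends continuously on $\phi$ in $L^1$ and has finite moments of all orders. It satisfies the local conservation laws for mass, momentum and energy, as well as (1.2) with $b$ in place of $u$. The quantity $\iint|x-\xi t|^2f\,dx\,dv$ is conserved. For these standard facts see [DiL89] and [CIP94, Sec. 5.3].

We will use two properties of the collision law. The first is
$$
|v'|^2\le|v|^2+|v_*|^2 .
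$$
The second is Archimedes' theorem: for fixed $v\ne v_*$, the component $\xi'$ of $v'$ is *uniformly distributed on an interval of length $u$*.

Throughout this section, $\phi$ is bounded and compactly supported, has mass $M\in(0,1]$, and satisfies
$$
\iint\phi\,\big(1+x^2+|v|^2+|\log\phi|\big)\,dx\,dv+M\log\frac1M\ \le\ \varepsilon. \tag{2.2}
$$
The number $\varepsilon\in(0,1)$ will be taken small. Constants $C$ do not depend on $\varepsilon$, $n$ or $\phi$. By conservation, $\iint(1+|v|^2)f(t)\le\varepsilon$ for all $t$.

### 2.2 Mass in cones and along rays

The entropy enters our estimates only through the next lemma.

**Lemma 2.1 (Cone estimate).** *For all $t\in[0,1]$ and $x\in\mathbb R$ we have*
$$
\int_0^1\frac1{|s-t|}\iint\mathbf 1_{\{|y-x|\le2|s-t|(1+|v|)\}}\,f(s,y,v)\,dy\,dv\,ds\le C\varepsilon .
$$

**Proof.** Let
$$
\Psi(y,v)=\frac12\log_+\frac1{|y-x|}-|v|^2-|y-\xi t|^2 .
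$$
Then $\iint e^\Psi\le C$, and Jensen's inequality gives
$$
\iint f(t)\,\Psi\le\iint f(t)\log f(t)+M\log\frac CM .
$$
By the entropy inequality, the conservation laws and (2.2), this implies
$$
\int\rho(t,y)\log_+\frac1{|y-x|}\,dy\le C\varepsilon. \tag{2.3}
$$

Set $\tau=|s-t|\le1$. The particles with $|v|>\tau^{-1/2}$ have mass at most $\varepsilon\tau$. All other particles in the integral satisfy $|y-x|\le4\sqrt\tau$. We test the conservation of mass with a cutoff that equals $1$ for $|y-x|\le4\sqrt\tau$, vanishes for $|y-x|\ge5\sqrt\tau$, and has Lipschitz constant $\tau^{-1/2}$. This gives
$$
\int_{|y-x|\le4\sqrt\tau}\rho(s,y)\,dy\le\int_{|y-x|\le5\sqrt\tau}\rho(t,y)\,dy+\varepsilon\sqrt\tau .
$$
It remains to integrate with respect to $d\tau/\tau$ and to use (2.3) together with
$$
\int_0^1\mathbf 1_{\{|y-x|\le5\sqrt\tau\}}\,\frac{d\tau}\tau=2\log_+\frac5{|y-x|}.\qquad\blacksquare
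$$

A first consequence is that the regularization changes the relevant collision rates by at most a factor $2$. The combination of angular averaging with the entropy bound in the proof follows an idea of [BCP06].

**Corollary 2.2 (Density bound).** *Let $\rho_\phi=\int\sup_x\phi\,dv$. If $\varepsilon$ is small enough, then $\rho\le2\rho_\phi$ a.e. on $[0,1]\times\mathbb R$. In particular, for $n\ge2\rho_\phi$ and $t\le1$ we have*
$$
b\ge\tfrac12\min\{u,n\}. \tag{2.4}
$$

**Proof.** Let $A\le n$ be the essential supremum of $\rho/(1+\rho/n)$ over $[0,1]\times\mathbb R$. The law of $\xi'$ has density at most $1/u$, and $|\xi'|\le2\max\{|v|,|v_*|\}$. Hence
$$
\iint\Gamma(s,y,\xi,v_2,v_3)\,dv_2\,dv_3\le2A\int\mathbf 1_{\{|\xi|\le2|v_*|\}}\,f(s,y,v_*)\,dv_* .
$$
We insert this into
$$
f(t,x,v)\le\phi(x-\xi t,v)+\int_0^t\Gamma\big(s,x-\xi(t-s),v\big)\,ds
$$
after integration in $v$, and substitute $y=x-\xi(t-s)$ for $\xi$. Lemma 2.1 gives $\rho\le\rho_\phi+C\varepsilon A$. Since $A\le\operatorname{ess\,sup}\rho$, the assertion follows for $C\varepsilon\le1/2$. ∎

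Next we consider the integral of the density along a ray,
$$
\Lambda(s,x,\xi):=\int_s^1\rho\big(r,x+\xi(r-s)\big)\,dr .
$$
The flux identity used below is the one behind the functional of Bony and Cercignani.

**Lemma 2.3 (Ray estimate).** *For every $s\in[0,1]$, a.e. $x\in\mathbb R$, and every bounded interval $I$ we have*
$$
\int_I\Lambda(s,x,\xi)^{1/2}\,d\xi\le C\sqrt{\varepsilon\,|I|}.
$$

**Proof.** Write $\gamma(r)=x+\xi(r-s)$ and $\rho=\int f_*\,dv_*$. We split $\Lambda=\Lambda_1+\Lambda_2$, where $\Lambda_1$ is the contribution of the pairs $(\xi,v_*)$ with $|\xi|\ge\max\{1,2|\xi_*|\}$.

The local conservation of mass and momentum shows, for a.e. $(x,\xi)$, that
$$
\int_s^1\!\int(\xi_*-\xi)^2f(r,\gamma(r),v_*)\,dv_*\,dr=\Big[\int_{\gamma(r)}^\infty\int(\xi_*-\xi)\,f(r,y,v_*)\,dv_*\,dy\Big]_{r=s}^{r=1}\le2\varepsilon(1+|\xi|).
$$
Therefore $\Lambda_1\le16\varepsilon/|\xi|$, and $\int_I\Lambda_1^{1/2}\,d\xi\le C\sqrt{\varepsilon|I|}$.

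The pairs contributing to $\Lambda_2$ satisfy $|\xi|\le2(1+|v_*|)$. Substituting $y=\gamma(r)$ for $\xi$ and using Lemma 2.1, we find $\int_{\mathbb R}\Lambda_2\,d\xi\le C\varepsilon$. The Cauchy–Schwarz inequality completes the proof. ∎

### 2.3 The recollision estimate

For densities $0\le p,q\le f$ and a weight $\psi(v,v_*)\ge0$ we set
$$
\langle p,q;\psi\rangle_t:=\int_0^t\!\int\!\iint\psi(v,v_*)\;b\;p(s,x,v)\,q(s,x,v_*)\,dv\,dv_*\,dx\,ds,\qquad t\le1 .
$$
This is the weighted number of collisions between particles of $p$ and particles of $q$ up to time $t$.

Let $S\ge0$ be a source, consisting of an integrable function of $(s,x,v)$ and possibly an integrable datum at $s=0$. By the *density emitted by $S$* we mean the solution $p$ of
$$
\partial_tp+\xi\partial_xp+\nu p=S
$$
that vanishes for negative times. Integration along characteristics gives
$$
\langle p,f;1\rangle_t=\int_{\{s\le t\}}\Big(1-\exp\Big(-\int_s^t\nu\big(r,x+\xi(r-s),v\big)\,dr\Big)\Big)\,dS(s,x,v). \tag{2.5}
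$$

A *fan of width $w$* is a probability measure in $(s,x,v)$ for which $(s,x)$ is fixed and $\xi$ is uniformly distributed on an interval of length $w$. By Lemma 2.3, for all $s$ and a.e. $x$,
$$
\text{the mean of }\Lambda^{1/2}\text{ over a fan of width }w\text{ is at most }C\sqrt{\varepsilon/w}. \tag{2.6}
$$
The gain term $\Gamma$ is a superposition of fans: a collision with relative speed $u$ contributes a fan of width $u$.

**Proposition 2.4 (Recollisions).** *Let $0\le k\le4$ and let $p$ be emitted by $S$. Then*
$$
\langle p,f;|v|^ku^{-1/2}\rangle_t\le\int_{\{s\le t\}}|v|^k\,\Lambda(s,x,\xi)^{1/2}\,dS. \tag{2.7}
$$
*For $S=\Gamma$ the right-hand side is at most $C\sqrt\varepsilon\,\langle f,f;|v|^ku^{-1/2}\rangle_t$, and this quantity is finite.*

**Proof.** Since $b\le u$, we have
$$
\int b\,u^{-1/2}f_*\,dv_*\le\int b^{1/2}f_*\,dv_*\le\sqrt{\nu\rho}.
$$
Along the characteristic starting at $(s,x,v)$, the Cauchy–Schwarz inequality gives
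$$
\int_s^te^{-\int_s^r\nu}\sqrt{\nu\rho}\,dr\le\Big(\int_s^t\nu\,e^{-2\int_s^r\nu}\,dr\Big)^{1/2}\Lambda^{1/2}\le\Lambda^{1/2}.
$$
Integration against $|v|^k\,dS$ proves (2.7).

For $S=\Gamma$ we use $|v'|^k\le C(|v|^k+|v_*|^k)$, apply (2.6) with $w=u$, and use the symmetry in $(v,v_*)$. Finiteness follows from $b\,u^{-1/2}\le u^{1/2}$, the boundedness of $\rho$, and the finiteness of the moments. ∎

## 3 Layered initial data

### 3.1 The layers and the seed

The $j$th layer has mass $m_j$, sliding speed $U_j$, time scale $t_j$, distance $L_j$ from the origin, and velocity spread $\eta_j$, given by
$$
m_j=(2/3)^j,\qquad U_j=2^{-j^2},\qquad t_j=2^{-j^3},\qquad L_j=t_jU_j^2,\qquad\eta_j=L_j^2 .
$$
We only use indices $j\ge j_0$, where $j_0$ is chosen large after $\varepsilon$ has been fixed. For such $j$ we have
$$
\begin{gathered}
\eta_j\le\min\Big\{\frac{L_j}4,\frac{U_{j+1}}{400}\Big\},\qquad L_{j+1}\le\frac{L_j}4,\qquad U_{j+1}\le\frac{U_j}4\le\frac1{16},\qquad t_j+U_j+L_j^{1/2}\le\varepsilon m_j,\\
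\frac{t_{j+1}}{L_j}\le U_j,\qquad t_{j+1}+\frac{600\,L_j}{U_{j+1}}\le t_j,\qquad\frac{m_jU_j}{U_{j+1}}\ge240 .
\end{gathered}\tag{3.1}
$$
The relations in the second line have the following roles. Layer $j$ is essentially untouched at time $t_{j+1}$. Most particles released by layer $j+1$ have time to cross it before $t_j$. Finally, it is opaque to these particles.

Fix a smooth even probability density $\alpha$ on $\mathbb R$ supported in $\{1\le|x|\le2\}$, and a smooth probability density $\beta$ on $\mathbb R^3$ supported in the unit ball. From now on $C$ may depend on $\alpha$ and $\beta$, but not on $j_0$ or the other parameters. We define
$$
\phi_j(x,v)=\frac{m_j}{L_j\eta_j^3}\,\alpha\Big(\frac x{L_j}\Big)\,\beta\Big(\frac{v-U_je_2}{\eta_j}\Big)\qquad\text{and}\qquad f_0=\sum_{j\ge j_0}\phi_j. \tag{3.2}
$$
The velocities of layer $j$ lie in the ball $K_j=\{|v-U_je_2|\le\eta_j\}$, and these balls are disjoint. Under free transport for $0\le t\le1$, layer $j$ stays in
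$$
A_j=\big\{\tfrac34L_j\le|x|\le\tfrac94L_j\big\},
$$
and these sets are disjoint as well.

For $J>j_0$ and $\theta\in[0,1]$ we replace the layers $j\ge J$ by a seed:
$$
\phi^{J,\theta}=\sum_{j_0\le j<J}\phi_j+\theta\,\zeta_J,\qquad\zeta_J(x,v)=\frac{m_J}{L_JU_J^3}\,\alpha\Big(\frac x{L_J}\Big)\,\mathbf 1_{[-U_J/2,\,U_J/2]^3}(v).
$$
The seed $\zeta_J$ has mass $m_J$ and is a superposition of fans of width $U_J$.

For every $r\ge1$ we have
$$
\iint\phi_j\,|\log\phi_j|^r+\iint\zeta_j\,|\log\zeta_j|^r\le C_r\,j^{3r}m_j. \tag{3.3}
$$
Since the summands have disjoint supports, $f_0$ and all $\phi^{J,\theta}$ satisfy (2.2) once $j_0$ is large. Moreover, as $J\to\infty$,
$$
\phi^{J,\theta}\to f_0\ \text{ in }L^1\qquad\text{and}\qquad\iint\phi^{J,\theta}\log\phi^{J,\theta}\to\iint f_0\log f_0, \tag{3.4}
$$
uniformly in $\theta$.

Choose an integer $n_J\ge\max\{J,2\rho_{\phi^{J,1}}\}$, and let $f=f^{J,\theta}$ be the solution of (2.1) with $n=n_J$ and datum $\phi^{J,\theta}$. All results of Section 2 apply to it, including (2.4). We decompose
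$$
f=g+h,\qquad g=\sum_{j_0\le j<J}g_j .
$$
Here $g_j$ is emitted by the datum $\phi_j$, and $h$ is emitted by $\Gamma$ together with the datum $\theta\zeta_J$. Thus $g_j$ describes the particles of layer $j$ that have not yet collided. It is supported in $A_j\times K_j$ and satisfies $\int g_j\,dv\le Cm_j/L_j$.

### 3.2 Upper bounds for the number of collisions

We introduce the quantities
$$
\begin{aligned}
D_j(t)&=\langle g_j,f;1\rangle_t,&N_j(t)&=\langle g_j,f;\mathbf 1_{\{|v_*|\le U_j/2\}}\rangle_t,\\
Z_k(t)&=\langle f,f;|v|^ku^{-1/2}\rangle_t,&H_k(t)&=\langle h,f;|v|^ku^{-1/2}\rangle_t .
\end{aligned}
$$
Then $D_j(t)=m_j-\iint g_j(t)$ is the mass lost by layer $j$, and $N_j(t)$ is the part lost in collisions with slow partners. Using $b\le1+|v_*|$ on the support of $g_j$, we obtain
$$
N_j(t)\le D_j(t)\le m_j\min\{1,Ct/L_j\}. \tag{3.5}
$$
By (3.1), the layers outside layer $j$ therefore satisfy
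$$
\sum_{j_0\le i<j}D_i(t_j)\le Ct_j/L_{j-1}\le C\varepsilon m_j\qquad\text{for }j>j_0. \tag{3.6}
$$

Particles of different $g_j$ do not meet, and $u\le2L_j^2$ within layer $j$. Hence
$$
\langle g,g;1\rangle_t\le\langle g,g;u^{-1/2}\rangle_t\le Ct\sum_j\frac{m_j^2}{L_j}\,L_j\le Ct. \tag{3.7}
$$
Finally, the inequality $u^{1/2}\le|v|^{1/2}+|v_*|^{1/2}$ and symmetry give
$$
\langle f,f;1\rangle_t\le2Z_{1/2}(t),\qquad\langle h,h;1\rangle_t\le2H_{1/2}(t),\qquad\langle f,f;|v|^3\rangle_t\le2Z_{7/2}(t). \tag{3.8}
$$
In the last estimate we also used Young's inequality.

**Proposition 3.1 (Bounds uniform in the number of layers).** *If $\varepsilon$ is small enough, the following holds for all $J>j_0$ and $\theta\in[0,1]$.*

(a) $\langle f,f;1+|v|^3\rangle_1\le C$ *and* $Z_{1/2}(1)\le C$.

(b) $H_{1/2}(t_j)\le C\sqrt\varepsilon\,m_j$ *for* $j_0\le j<J$.

(c) *If $\theta=0$, then $\langle f,f;1\rangle_t\le Ct$ for all $t\in[0,1]$.*

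**Proof.** We apply Proposition 2.4 to the two sources of $h$, using (2.6) for the seed. This gives
$$
H_k(t)\le C\sqrt\varepsilon\,\big(Z_k(t)+\theta\,m_JU_J^{k-1/2}\big),\qquad0\le k\le4. \tag{3.9}
$$

Let $k\in\{1/2,7/2\}$. We have
$$
Z_k(t)=H_k(t)+\sum_j\langle g_j,f;|v|^ku^{-1/2}\rangle_t,
$$
and we distinguish three kinds of partners of a particle $v\in K_j$.

- If $|v_*|\le U_j/2$, then $u\ge\frac38U_j$ and $|v|\le\frac98U_j\le1$. The weight is at most $2$, so the total contribution is at most $2\sum_jN_j(t)$.
- If $|v_*|>U_j/2$ and the partner belongs to $h$, then $|v|\le3|v_*|$. After exchanging $v$ and $v_*$, the total contribution is at most $3^kH_k(t)$.
- If the partner belongs to $g$, the total contribution is at most $Ct$ by (3.7).

We insert (3.9) and absorb the finite quantity $C\sqrt\varepsilon\,Z_k(t)$ into the left-hand side. The result is
$$
Z_k(t)\le C\Big(\sum_jN_j(t)+t+\theta m_J\Big),\qquad k\in\{1/2,7/2\}. \tag{3.10}
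$$
Together with (3.5) and (3.8), this proves (a).

For (b) we take $t=t_j$ in (3.10). The layers $i\ge j$ contribute at most $\sum_{i\ge j}m_i=3m_j$, and the others are controlled by (3.6). Thus $Z_{1/2}(t_j)\le Cm_j$, and (3.9) gives (b).

For $\theta=0$, symmetry, (3.7) and (3.9) yield
$$
Z_0(t)\le\langle g,g;u^{-1/2}\rangle_t+2H_0(t)\le Ct+C\sqrt\varepsilon\,Z_0(t).
$$
Hence $Z_0(t)\le Ct$. All collisions counted in $N_j$ have $u\le1$, so $\sum_jN_j(t)\le Z_0(t)$. Now (c) follows from (3.10) and (3.8). ∎

## 4 The chain reaction

By Proposition 3.1(c), without a seed layer $j$ loses at most $Ct_j\ll m_j$ up to time $t_j$. We now show that with the seed it loses a fixed fraction of its mass, however large $J$ is.

**Theorem 4.1 (Propagation through the layers).** *Let $\varepsilon$ be small enough and $\theta=1$. Then*
$$
N_j(t_j)\ge m_j/5\qquad\text{for }j_0\le j<J .
$$

**Proof.** We argue by downward induction. Assume that $j=J-1$, or that the estimate is known for $j+1$. It suffices to prove
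$$
N_j(t_j)\ge\big(\tfrac14-C\sqrt\varepsilon\big)\,m_j \tag{4.1}
$$
with $C$ independent of $j$ and $J$.

*Step 1. The depleted case.* Suppose that $D_j(t_j)\ge m_j/4$. A collision counted in $D_j$ but not in $N_j$ has its partner either in $g_j$, or in $h$ with $|v_*|>U_j/2$. In the second case $u\le4|v_*|$, so that $1\le2|v_*|^{1/2}u^{-1/2}$. By (3.7) and Proposition 3.1(b),
$$
D_j(t_j)-N_j(t_j)\le Ct_j+2H_{1/2}(t_j)\le C\sqrt\varepsilon\,m_j,
$$
which gives (4.1). From now on we assume $D_j(t_j)<m_j/4$.

*Step 2. The incoming particles.* We select a part $S$ of the source of $h$ with the following properties:

(i) Its total mass $|S|$ lies between $\frac25m_{j+1}=\frac4{15}m_j$ and $2m_{j+1}$.

(ii) It is supported in $\{s\le t_{j+1},\ x\in A_{j+1},\ |v|\le2U_{j+1}\}$.

(iii) It is a superposition of fans of width at least $\frac38U_{j+1}$.

For $j=J-1$ we take the seed $\zeta_J$. Otherwise we put $q=f\,\mathbf 1_{\{|v|\le U_{j+1}/2\}}$. Since $q$ and $g_{j+1}$ have disjoint velocity supports,
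$$
ff_*\ \ge\ g_{j+1}(v)\,q(v_*)+q(v)\,g_{j+1}(v_*).
$$
Let $S$ be the part of $\Gamma$ generated by the right-hand side up to time $t_{j+1}$. Each of the two terms produces the mass $N_{j+1}(t_{j+1})$, so
$$
|S|=2N_{j+1}(t_{j+1}).
$$
This is the doubling on which the construction rests. Property (i) follows from the induction hypothesis and (3.5). Property (ii) follows from $|v'|^2\le|v|^2+|v_*|^2$, and (iii) from $u\ge\frac38U_{j+1}$.

Let $p\le h$ be the density emitted by $S$.

*Step 3. Almost all incoming particles collide.* By (iii), the part of $S$ with $|\xi|<U_{j+1}/200$ has mass at most $\frac8{300}|S|<0.03\,|S|$.

Consider a characteristic $\gamma(r)=x+\xi(r-s)$ starting in the remaining part, say with $\xi>0$. At time $s$ it lies to the left of $A_j^+:=A_j\cap(0,\infty)$. At time $t_j$ it lies to the right of $A_j^+$, because by (3.1) it has traveled at least the distance $3L_j$.

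Define
$$
\bar g(r,y,v_*)=g_j\big(t_j,\,y+\xi_*(t_j-r),\,v_*\big),\qquad0\le r\le t_j .
$$
This solution of the free transport equation satisfies $\bar g\le g_j$, since $g_j$ decreases along characteristics. Its mass in $A_j^+$ is at least $m_j/2-D_j(t_j)\ge m_j/4$. The characteristic $\gamma$ overtakes each of these particles during $[s,t_j]$, with
$$
0<\xi-\xi_*\le3U_{j+1}.
$$
A change of variables therefore gives
$$
\int_s^{t_j}\!\int g_j\big(r,\gamma(r),v_*\big)\,dv_*\,dr\ \ge\ \frac{m_j/4}{3U_{j+1}} .
$$
For $|v|\le2U_{j+1}$ and $v_*\in K_j$ we have $\frac38U_j\le u\le1$. Hence $b\ge\frac3{16}U_j$ by (2.4), and
$$
\int_s^{t_j}\nu\big(r,\gamma(r),v\big)\,dr\ \ge\ \frac{m_jU_j}{64\,U_{j+1}}\ \ge\ \frac{15}4 .
$$
The same holds for $\xi<0$. Since $e^{-15/4}<0.03$, formula (2.5) and (i) yield
$$
\langle p,f;1\rangle_{t_j}\ \ge\ (0.97)^2\cdot\tfrac4{15}\,m_j\ \ge\ \tfrac14\,m_j. \tag{4.2}
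$$

*Step 4. Almost all partners belong to layer $j$.* We split $f$ in (4.2) into four parts.

For partners in $h$, estimate (3.8) and Proposition 3.1(b) give
$$
\langle p,h;1\rangle_{t_j}\le\langle h,h;1\rangle_{t_j}\le C\sqrt\varepsilon\,m_j .
$$

For partners in an inner layer $i>j$ we have $u\le4U_{j+1}$. Using (2.7) with $k=0$, then (2.6), (iii) and (i), we find
$$
\sum_{i>j}\langle p,g_i;1\rangle_{t_j}\le2U_{j+1}^{1/2}\,\langle p,f;u^{-1/2}\rangle_{t_j}\le C\sqrt\varepsilon\,|S|\le C\sqrt\varepsilon\,m_j .
$$

Partners in the outer layers $i<j$, if there are any, contribute at most $C\varepsilon m_j$ by (3.6).

Finally, the particles of $p$ have speed at most $2U_{j+1}\le U_j/2$, so
$$
\langle p,g_j;1\rangle_{t_j}\le N_j(t_j).
$$
Inserting the four estimates into (4.2) proves (4.1). ∎

To pass to the limit, we express this result through a linear functional of $f$. Let
$$
\mathcal M_j(f):=\frac1{m_j}\int_{\mathbb R}\int_{K_j}f\,dv\,dx,
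$$
so that $\mathcal M_j(f_0)=1$.

**Corollary 4.2 (Separation of the two regimes).** *If $\varepsilon$ is small enough, then for $j_0\le j<J$ we have*
$$
\mathcal M_j\big(f^{J,0}(t_j)\big)\ge\tfrac9{10}\qquad\text{and}\qquad\mathcal M_j\big(f^{J,1}(t_j)\big)\le\tfrac56 .
$$

**Proof.** Since the balls $K_i$ are disjoint,
$$
m_j\,\mathcal M_j(f(t))=m_j-D_j(t)+\int_{\mathbb R}\int_{K_j}h(t)\,dv\,dx .
$$
For $\theta=0$, Proposition 3.1(c) gives $D_j(t_j)\le Ct_j\le C\varepsilon m_j$, and the first estimate follows.

For $\theta=1$, Theorem 4.1 gives $D_j(t_j)\ge m_j/5$, and we have to bound the last integral. The seed has no velocities in $K_j$. A collision can produce $v'\in K_j$ only if $\max\{|v|,|v_*|\}\ge U_j/2$. It does so with probability at most $\min\{1,2\eta_j/u\}\le(2\eta_j/u)^{1/2}$. Consequently, by Proposition 3.1(a) and (3.1),
$$
\int_{\mathbb R}\int_{K_j}h(t_j)\,dv\,dx\le C\Big(\frac{\eta_j}{U_j}\Big)^{1/2}Z_{1/2}(1)\le CL_j^{1/2}\le C\varepsilon m_j .
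$$
Thus $\mathcal M_j(f^{J,1}(t_j))\le\frac45+C\varepsilon$. ∎

## 5 Nonuniqueness

We use the stability theorem of DiPerna and Lions in the following form, see [DiL89], [CIP94, Sec. 5.3], and [DiL91] for the entropy inequality. These references are written for $x\in\mathbb R^3$. The proof is the same on $\mathbb R\times\mathbb T^2$, which contains the plane-symmetric case, because the averaging lemma is local and the weight $x^2$ confines the mass.

**Theorem 5.1 (DiPerna–Lions).** *Let $f^J$ solve (2.1) with $n=n_J\to\infty$ and with data $\phi^J$ for which $\iint\phi^J(1+x^2+|v|^2+|\log\phi^J|)$ is bounded. Assume that $\phi^J\to f_0$ in $L^1$ and $\iint\phi^J\log\phi^J\to\iint f_0\log f_0$. Then there are a subsequence and a renormalized solution $f\in C([0,\infty);L^1)$ of (1.1) with $f(0)=f_0$ such that:*

- *$f^J(t)\rightharpoonup f(t)$ weakly in $L^1$ for every $t\ge0$;*
- *$\int f^J\psi\,dv\to\int f\psi\,dv$ strongly in $L^1((0,T)\times\mathbb R)$ for all $T>0$ and $\psi\in C_c(\mathbb R^3)$;*
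- *$f$ takes values in $\mathbf X$ and satisfies (1.2).*

*Moreover, a renormalized solution with $Q^\pm(f)\in L^1_{\rm loc}$ solves (1.1) in the sense of distributions and along almost every characteristic.*

We can now prove the main result.

**Theorem 5.2 (Nonuniqueness in the entropy class).** *For every $\delta>0$ there is a datum $f_0\in\mathbf X$, supported in $\{|x|+|v|\le\delta\}$ and smooth away from $(x,v)=(0,0)$, with*
$$
\iint f_0\,\big(1+|v|^2+|\log f_0|\big)\le\delta\qquad\text{and}\qquad\iint f_0\,|\log f_0|^r<\infty\ \text{ for all }r\ge1,
$$
*for which (1.1) has a continuum of global renormalized solutions, pairwise different on $[0,1]$, with the following properties.*

(a) *Each of them satisfies the entropy inequality (1.2) and*
$$
\int_0^1\!\iint(1+|v|^3)\,\big(Q^+(f)+Q^-(f)\big)\,dx\,dv\,dt<\infty. \tag{5.1}
$$

(b) *On $[0,1]$ each of them solves (1.1) in the sense of distributions and satisfies the local conservation laws for mass, momentum and energy.*

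(c) *Two of them differ at a sequence of times tending to $0$.*

**Proof.** Fix $\varepsilon\le\delta$ small enough for Sections 2–4. Then choose $j_0$ so large that (2.2) and (3.1) hold and that the function $f_0$ from (3.2) is supported in $\{|x|+|v|\le\delta\}$. The sum in (3.2) is locally finite away from the origin, and the logarithmic moments are finite by (3.3).

*Step 1. Limits of the regularized solutions.* Let $(\theta_J)$ be any sequence in $[0,1]$. By (3.4) and Theorem 5.1, a subsequence of $f^J:=f^{J,\theta_J}$ converges to a renormalized solution $f$ satisfying (1.2). Its initial datum is $f_0$, regardless of the choice of $(\theta_J)$.

Along a further subsequence, the velocity averages against a countable dense family of test functions converge for a.e. $(t,x)$. For such $(t,x)$, the measures $f^J(t,x,v)\,dv$ converge vaguely to $f(t,x,v)\,dv$, and so do their tensor squares. By lower semicontinuity, Fatou's lemma, (2.4) and Proposition 3.1(a), we obtain for every $R\ge1$ that
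$$
\int_0^1\!\int\!\iint(1+|v|^3)\min\{u,R\}\,ff_*\,dv\,dv_*\,dx\,dt\le C .
$$
Letting $R\to\infty$ gives (5.1) for $Q^-$. The bound for $Q^+$ follows from $|v'|^3\le C(|v|^3+|v_*|^3)$. This proves (a).

By the last assertion of Theorem 5.1, $f$ solves (1.1) on $[0,1]$ in the sense of distributions and along characteristics. In particular, $\iint(1+|v|^3)f(t)$ is bounded on $[0,1]$. We may therefore multiply (1.1) by $1$, $v$ and $|v|^2$ and integrate in $v$. The collision integrals converge absolutely and vanish, which proves (b).

*Step 2. Instantaneous separation.* Let $f^{(0)}$ and $f^{(1)}$ be limits obtained for $\theta_J\equiv0$ and $\theta_J\equiv1$. Since $\mathcal M_j$ is weakly continuous on $L^1$, Corollary 4.2 gives
$$
\mathcal M_j\big(f^{(1)}(t_j)\big)\le\tfrac56<\tfrac9{10}\le\mathcal M_j\big(f^{(0)}(t_j)\big)\qquad\text{for all }j\ge j_0 .
$$
As $t_j\to0$, this proves (c).

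*Step 3. A continuum of solutions.* Let $a\in[\frac56,\frac9{10}]$. For fixed $J$, the map $\theta\mapsto\mathcal M_{j_0}(f^{J,\theta}(t_{j_0}))$ is continuous, because solutions of (2.1) depend continuously on the datum. By Corollary 4.2 and the intermediate value theorem, it takes the value $a$ at some $\theta_J$. Step 1 now gives a solution with datum $f_0$ and
$$
\mathcal M_{j_0}\big(f(t_{j_0})\big)=a .
$$
Different values of $a$ give different solutions. ∎

**Remark 5.3 (Scope of the construction).** The datum $f_0$ belongs to no space $L^p$ with $p>1$, and we do not decide uniqueness for such data. The construction also uses collisions with arbitrarily small relative speed. It therefore does not apply to kernels that are truncated to vanish for small $u$.
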